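\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\ot{\otimes}
\newcommand\C{\mathbb C}
\newcommand\cA{\mathcal A}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\newcommand\tr{\operatorname{tr}}
\newcommand\rng{\operatorname{rng}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}

\begin{document}
\title{Self-testing of all pure multipartite entangled states\\
up to complex conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum state is self-tested by a Bell experiment if the outcome
probabilities alone determine it up to local isometries. This is known to be
possible for all pure entangled states of two parties and, up to complex
conjugation, for those of any number of qubits. We prove it, up to complex
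conjugation, for any number of parties and arbitrary finite local dimensions.
The test is robust and also certifies any prescribed finite family of local
projections. The proof constructs a trace from the observed probabilities and
then applies Moln\'ar's method of proving Wigner's theorem by linear extension.
\end{abstract}

\section{Introduction and statement of the main result}

Let $H_1,\ldots,H_n$ be finite dimensional complex Hilbert spaces, one for each
of $n\geq2$ separated parties. A vector $\psi\in H_1\ot\cdots\ot H_n$ is
\emph{genuinely entangled} if it is not a product vector with respect to any
division of the parties into two nonempty groups. A \emph{measurement} is a
finite family of positive operators, called its outcomes, whose sum is $1$. It
is projective if the outcomes are projections. An \emph{experiment} consists of
finitely many measurements on each $H_j$.

Suppose that unknown devices reproduce the probabilities which an experiment
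gives in the state $\psi$. To be precise, a \emph{$\delta$-realization}
consists of Hilbert spaces $K_0,\ldots,K_n$ of any dimension, a unit vector
$\Psi\in K_0\ot\cdots\ot K_n$, and a measurement $(E(Q_a))_a$ on $K_j$ for each
measurement $(Q_a)_a$ of party $j$, such that
\[
\bigl|\la E(Q_1)\cdots E(Q_n)\Psi,\Psi\ra-
\la(Q_1\ot\cdots\ot Q_n)\psi,\psi\ra\bigr|\leq\delta
\]
whenever $Q_j$ is an outcome of party $j$ for each $j$. The space $K_0$ belongs
to no party and accounts for mixed states. Outcomes are always understood to be
labelled by their measurements. Thus an operator $Q$ which occurs in two
measurements may have two different representatives $E(Q)$.

The self-testing problem, which goes back to Mayers and Yao \cite{MY}, asks for
an experiment which forces $\Psi$ to be $\psi$, up to local isometries and an
auxiliary factor. One further ambiguity must be allowed. Conjugating the state
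and all outcomes in fixed local bases changes no probability, and neither does
a superposition of the two versions in which every party knows the version
\cite{MM}. Can every pure entangled state be self-tested in this sense? We
refer to \cite{SB} for the background of this question.

Coladangelo, Goh and Scarani \cite{CGS} gave a positive answer for two parties.
For more parties, tests were found for special families such as graph states
\cite{McK}, Dicke states and states with a Schmidt decomposition \cite{SCAA}.
Balanz\'o-Juand\'o, Coladangelo, Augusiak, Ac\'in and \v Supi\'c \cite{BCAAS}
settled the case in which every $H_j$ is two-dimensional. All pure states can
be certified if one leaves the Bell scenario and uses a network with additional
parties and sources \cite{SBRAH}. As far as we know, the question itself has
remained open for three or more parties in higher local dimensions. Our main
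result answers it.

We may assume that the one-party marginals of $\psi$ are invertible, since each
$H_j$ can be replaced by the range of the corresponding marginal. Let
$\eta_+,\eta_-$ be the standard basis of $\C^2$, and for a projection $P$ on
$H_j$ let $\widetilde P=P\oplus\overline P$, acting on $H_j\ot\C^2$. We omit
identity factors and reorder tensor factors freely.

\begin{main}
Let $n\geq2$ and let $\psi\in H_1\ot\cdots\ot H_n$ be a genuinely entangled
unit vector with invertible one-party marginals. For each $j$, let $\cR_j$ be a
finite set of projections on $H_j$. There is an experiment, containing the
measurements $(P,1-P)$ for all $P\in\cR_j$, with the following property.

For every $\varepsilon>0$ there is $\delta>0$ such that every
$\delta$-realization admits Hilbert spaces $L_j$, isometries
$V_j:K_j\to H_j\ot\C^2\ot L_j$ and vectors
$\chi_\pm\in K_0\ot L_1\ot\cdots\ot L_n$ satisfying
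\begin{equation}\label{E:state}
\bigl\|(V_1\ot\cdots\ot V_n)\Psi-\psi\ot\eta_+^{\ot n}\ot\chi_+
-\overline\psi\ot\eta_-^{\ot n}\ot\chi_-\bigr\|\leq\varepsilon
\end{equation}
and
\begin{equation}\label{E:meas}
\|(V_jE(P)-\widetilde PV_j)\Psi\|\leq\varepsilon
\qquad(P\in\cR_j,\ j=1,\ldots,n).
\end{equation}
For a $0$-realization these conclusions hold with $\varepsilon=0$.
\end{main}

At the end of the paper we deduce the corresponding statement for arbitrary
pure states. We also show that the conjugate term in \eqref{E:state} can be
avoided precisely when local unitaries carry $\psi$ to $\overline\psi$.

The method comes from Moln\'ar's paper \cite{Mol} on maps preserving principal
angles. He observed that a map on projections which preserves $\tr PQ$ respects
all linear relations. He then showed that its linear extension is a Jordan
homomorphism, and obtained Wigner's unitary--antiunitary alternative from the
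theorem of Jacobson and Rickart. In our setting the same alternative produces
the two terms in \eqref{E:state}. Related tools have appeared in self-testing
before. Wigner's theorem is used in \cite{MO,NPVA} for prepare-and-measure
experiments, where the dimension is assumed known. Jordan algebras are used in
\cite{CMV} to certify all real projective measurements on a maximally entangled
state of two parties.

\section{Proof}

The plan is to construct, for each party, a positive functional $\tau$ which
commutes with the operators $E(P)$ and satisfies $\tau(E(P)E(Q))=\tr PQ$. For
two parties it comes from a Bell inequality. For more parties we condition on
outcomes of all but two of them, as in \cite{SCAA,BCAAS}. The difficulty is
that a conditional state may occupy only a small subspace of $H_j$, and this
subspace changes with the outcomes. We connect the conditional states by
measurements which are rigid on two such subspaces at once.

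It is convenient to work with commuting operators first. A \emph{model} of an
experiment for a vector $\psi$, not necessarily normalized, consists of a
vector $\Psi$ in a Hilbert space, mutually commuting von Neumann algebras
$\cA_1,\ldots,\cA_n$ on that space, and a projective measurement $(E(Q_a))_a$
in $\cA_j$ for each measurement of party $j$, such that
\[
\la E(Q_1)\cdots E(Q_n)\Psi,\Psi\ra=\la(Q_1\ot\cdots\ot Q_n)\psi,\psi\ra .
\]
Summing over outcomes gives the same equality with any factors omitted.

Inner products are linear in the first variable. We write $y^*$ for the
functional $\la\,\cdot\,,y\ra$, so $xy^*$ is an operator of rank at most one.
For a functional $\omega$ on a von Neumann algebra $\cA$ and $b,c\in\cA$, put
$(b\omega c)(a)=\omega(cab)$. With this convention functionals multiply like
density operators. The support of a normal positive functional $\omega$ is the
smallest projection $s$ with $\omega(1-s)=0$. We have $\omega=s\omega s$, and
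$\omega(a^*a)=0$ implies $as=0$. If $q$ is a projection with $\omega(q)=0$,
then $q\omega=\omega q=0$.

Let $S$ be a Hilbert space with $2\leq\dim S<\infty$. A finite set $\cP$ of
rank-one projections on $S$ is \emph{rich} if the real span of
$\{P\ot P:P\in\cP\}$ contains $Q\ot Q$ for every rank-one projection $Q$. A set
of unit vectors is rich if the corresponding projections form a rich set.
Taking a partial trace shows that a rich set spans the self-adjoint operators.
It therefore generates $B(S)$ as a real algebra.

A \emph{Wigner pair} on $S$ is a pair $(\pi,\tau)$, where $\tau$ is a normal
positive functional on $\cA$ with support $s$, and $\pi:B(S)\to s\cA s$ is a
real-linear $*$-homomorphism such that
\[
\pi(1)=s,\qquad \pi(b)\tau=\tau\pi(b)\qquad(b\in B(S)).
\]
The pair \emph{extends} a map $E$ from $\cP$ to the projections of $\cA$ if
$E(P)s=\pi(P)$ for all $P\in\cP$. Taking adjoints, we see that $s$ then
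commutes with every $E(P)$.

The first lemma is the argument of \cite[Lemmas 1 and 2]{Mol}, adapted to a
finite set of projections and a general trace.

\begin{lemma}\label{L:wigner}
Let $\cP$ be rich, let $E$ map $\cP$ to the projections of $\cA$, and let
$\tau$ be a normal positive functional on $\cA$ with $\tau(1)=\dim S$. Suppose
that
\[
E(P)\tau=\tau E(P),\qquad \tau(E(P)E(Q))=\tr PQ\qquad(P,Q\in\cP).
\]
Then there is a Wigner pair $(\pi,\tau)$ extending $E$, and
$\tau(\pi(a)\pi(b))=\tr ab$ for self-adjoint $a,b$.
\end{lemma}

\begin{proof}
The unitary $1-2E(P)$ leaves $\tau$ invariant, so $E(P)$ commutes with the
support $s$ of $\tau$. For real numbers $c_P$ we have
\[
\tau\Bigl(\bigl(\textstyle\sum c_PE(P)\bigr)^2\Bigr)
=\tr\bigl(\textstyle\sum c_PP\bigr)^2 .
\]
Hence $\sum c_PP=0$ implies $\sum c_PE(P)s=0$, and $P\mapsto E(P)s$ extends to
a real-linear map $\Phi$ on the self-adjoint operators. It satisfies
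$\tau(\Phi(a))=\tr a$ and $\tau(\Phi(a)\Phi(b))=\tr ab$. In particular
$\tau((s-\Phi(1))^2)=0$, so $\Phi(1)=s$.

The expression $\Phi(a)^2-(\tr a)\Phi(a)$ is a linear function of $a\ot a$ and
vanishes on $\cP$. By richness, $\Phi$ sends every rank-one projection to a
projection. Projections with sum $s$ are mutually orthogonal, so the spectral
theorem gives $\Phi(a^2)=\Phi(a)^2$. Thus the complex-linear extension of
$\Phi$ is a Jordan $*$-homomorphism. Every Jordan $*$-homomorphism from a full
matrix algebra into a $C^*$-algebra is the sum of a $*$-homomorphism $\Phi_+$
and a $*$-antihomomorphism $\Phi_-$ with orthogonal ranges \cite{JR,Kad}. Put
$\pi(b)=\Phi_+(b)+\Phi_-(b^*)$. This is a real-linear $*$-homomorphism which
agrees with $\Phi$ on self-adjoint operators. Its range is the real algebra
generated by the $E(P)s$, so it lies in $s\cA s$ and commutes with $\tau$.
\end{proof}

We shall need to recover a Wigner pair from one functional. Let $0\neq u\in S$
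and choose $b_k\in B(S)$ with $\sum_kb_kuu^*b_k^*=1$. Write $b_k$ as a real
polynomial in the elements of $\cP$, and let $g_k$ be the same polynomial in
the $E(P)$. Every Wigner pair extending $E$ satisfies $g_ks=\pi(b_k)$, and
therefore
\begin{equation}\label{E:recover}
\tau=\sum_kg_k\bigl(\pi(uu^*)\tau\bigr)g_k^* .
\end{equation}
Consequently $E$, $u$ and the functional $\pi(uu^*)\tau$ determine $\tau$,
hence $s$, and hence $\pi$.

We now treat two parties. Testing two-dimensional Schmidt blocks with the
tilted CHSH inequality of \cite{AMP} is the method of \cite{YN,CGS}, and the
sum of squares below is from \cite{YN,BP}. That perfect correlations give rise
to traces is known from \cite{PSSTW}. We include the proof because we need the
conclusion in a particular form.

\begin{theorem}\label{T:two}
Let $\varphi\in H_1\ot H_2$ be entangled, let $\rho=\tr_2\varphi\varphi^*$, and
let $\cP$ be a rich set of projections on $S=\rng\rho$. There is an experiment,
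in which the first party has the measurements $(P,1-P)$ for $P\in\cP$, with the
following property. In every model for $\varphi$, with vector $\Theta$, there
is a Wigner pair $(\pi,\tau)$ on $S$ which extends $E$ on $\cP$ and satisfies
\[
\la a\Theta,\Theta\ra=(\pi(\rho)\tau)(a)\qquad(a\in\cA_1).
\]
\end{theorem}

\begin{proof}
Take a Schmidt decomposition $\varphi=\sum_{k=1}^rt_ke_k\ot f_k$ with
$t_1\geq\cdots\geq t_r>0$. For $k<l$ and $\zeta\in\{1,i\}$ define
$\theta,\mu\in(0,\pi/4]$ by $\tan\theta=t_l/t_k$ and $\tan\mu=\sin2\theta$, and
put
\[
X=\zeta e_ke_l^*+\bar\zeta e_le_k^*,\qquad
X'=\bar\zeta f_kf_l^*+\zeta f_lf_k^*,\qquad
N_\pm=\cos\mu\,(f_kf_k^*-f_lf_l^*)\pm\sin\mu\,X' .
\]
Besides the measurements $(P,1-P)$, give the first party the spectral
measurements of all the $X$, and the measurement consisting of the $e_ke_k^*$
and the complement of their sum. Give the second party the spectral
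measurements of all the $N_\pm$, and the analogous measurement containing the
$f_kf_k^*$.

In a model put $E_k=E(e_ke_k^*)$ and $F_k=E(f_kf_k^*)$. Let $\hat X$ and
$\hat N_\pm$ be obtained from $X$ and $N_\pm$ by replacing their spectral
projections by their representatives, and let
$\hat X'=(\hat N_+-\hat N_-)/(2\sin\mu)$. For projections $e\in\cA_1$ and
$f\in\cA_2$ we have $\|(e-f)\Theta\|^2=\la(e+f-2ef)\Theta,\Theta\ra$. The
prescribed probabilities therefore give
\[
\Theta_k:=E_k\Theta=F_k\Theta,\qquad \|\Theta_k\|=t_k,\qquad
\Theta=\sum_k\Theta_k .
\]
Fix $k<l$ and $\zeta$. In the same way,
$\hat X^2\Theta=\hat N_\pm^2\Theta=\Theta_k+\Theta_l=:\Theta'$.

Consider the self-adjoint unitaries
\[
A_0=1-2E_l,\qquad A_1=\hat X+1-\hat X^2,\qquad
B_\pm=\hat N_\pm+1-\hat N_\pm^2 .
\]
They send $\Theta'$ to $(E_k-E_l)\Theta$, $\hat X\Theta$ and $\hat N_\pm\Theta$,
respectively. The operators $U=B_++B_-$ and $V=B_+-B_-$ anticommute, and
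$U^2+V^2=4$. Put $\alpha=2\cos\mu\cos2\theta$ and $\beta=4\cos\mu$, so that
$0\leq\alpha<2$ and $\beta^2=8+2\alpha^2$. The self-adjoint operators
\[
C=A_0(\alpha+U)+A_1V,\qquad D=A_1(U-\alpha)+A_0V
\]
satisfy $C^2+D^2=\beta^2$. The prescribed probabilities give
\[
\la C\Theta',\Theta'\ra=(\alpha\cos2\theta+2\cos\mu+2\sin\mu\sin2\theta)
\|\Theta'\|^2=\beta\|\Theta'\|^2 .
\]
Hence $C\Theta'=\beta\Theta'$ and $D\Theta'=0$. With $W=A_0A_1$, the second
equality reads $V\Theta'=W(\alpha-U)\Theta'$. Applying $V$ we get
\[
(4-U^2)\Theta'=W^2(\alpha^2-U^2)\Theta' .
\]
If $u$ is real, $|w|=1$ and $4-u^2=w^2(\alpha^2-u^2)$, then $w^2=-1$. Since $U$
and $W$ commute, the spectral theorem yields $W^2\Theta'=-\Theta'$, that is,
\begin{equation}\label{E:anti}
A_0A_1\Theta'=-A_1A_0\Theta' .
\end{equation}
It follows that
$\beta A_0\Theta'=A_0C\Theta'=(\alpha+U)\Theta'+W^2(\alpha-U)\Theta'=2U\Theta'$.
Substituting this in the formula for $V\Theta'$ and using \eqref{E:anti}, we
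obtain $V\Theta'=(\beta/2+\alpha A_0)A_1\Theta'$, or
\begin{equation}\label{E:mirror}
\sin2\theta\,\hat X'\Theta=(1+\cos2\theta\,A_0)\hat X\Theta .
\end{equation}

We have $\hat X\Theta=\hat X\Theta'$ and $\hat X'\Theta=\hat X'\Theta'$.
Applying $F_m$ and $E_m$, respectively, shows that
$\hat X\Theta_m=\hat X'\Theta_m=0$ for $m\neq k,l$. The vector $\hat X'\Theta'$
lies in $\rng(E_k+E_l)$, and by \eqref{E:mirror} so does $\hat X\Theta$.
Applying $F_k$ and $F_l$ to \eqref{E:anti} now shows that
$\hat X\Theta_k\in\rng E_l$ and $\hat X\Theta_l\in\rng E_k$. Thus
\eqref{E:mirror} splits into
\begin{equation}\label{E:swap}
t_k^{-1}\hat X'\Theta_k=t_l^{-1}\hat X\Theta_l\in\rng F_l,\qquad
t_l^{-1}\hat X'\Theta_l=t_k^{-1}\hat X\Theta_k\in\rng F_k .
\end{equation}

Put $\Xi=\sum_mt_m^{-1}\Theta_m$ and $\tau(a)=\la a\Xi,\Xi\ra$ for $a\in\cA_1$.
Then $\tau(1)=r$. The operators $e_me_m^*$ and $X$ form a real basis of the
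self-adjoint operators on $S$. Define real-linear maps $\Phi$ and $\Phi'$ by
sending them to $E_m,\hat X$ and to $F_m,\hat X'$, respectively. By
\eqref{E:swap}, $\Phi(a)\Xi=\Phi'(a)\Xi$ for all self-adjoint $a$. For every
outcome $Q$ of the first party, \eqref{E:swap} also gives
\[
\tau(E(Q)\hat X)=\la E(Q)\hat X'\Xi,\Xi\ra
=\frac{\la E(Q)\hat X'\Theta,\Theta\ra}{t_kt_l}
=\frac{\la(Q\ot X')\varphi,\varphi\ra}{t_kt_l}=\tr QX .
\]
Similarly $\tau(E(Q)E_m)=t_m^{-2}\la E(Q)F_m\Theta,\Theta\ra=\la Qe_m,e_m\ra$.
So $\tau(E(Q)\Phi(a))=\tr Qa$, and by linearity $\tau(\Phi(b)\Phi(a))=\tr ba$.
As $\Phi(1)\Xi=\Xi$, we find that
\[
\tau\bigl((E(P)-\Phi(P))^2\bigr)=1-2+1=0\qquad(P\in\cP).
\]
Hence $E(P)\Xi=\Phi(P)\Xi=\Phi'(P)\Xi$. Since $\Phi'(P)$ is self-adjoint and
commutes with $\cA_1$, it follows that $E(P)$ commutes with $\tau$. Also
$\tau(E(P)E(Q))=\tr PQ$ on $\cP$. Lemma~\ref{L:wigner} provides a Wigner pair,
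and $\pi(a)=\Phi(a)s$ for self-adjoint $a$. Finally
$\Theta=\pi(\rho^{1/2})\Xi$, which gives the asserted formula.
\end{proof}

Next we introduce the measurements on which we shall condition. Let $x$ be a
unit vector in a finite dimensional Hilbert space $H$. A \emph{filter for $x$}
is a measurement $(Q_0,Q_1,Q_2)$ on $H$ with $Q_0=\lambda xx^*$, where
$\lambda>0$ is called its weight. It is \emph{adapted} to a subspace $T$ if
there are $v_1,v_2\in T$ with
\[
Q_1v_1=Q_2v_2=0,\qquad \la v_1,x\ra\neq0,\qquad \la v_2,x\ra\neq0 .
\]
In other words, it is an unambiguous discrimination measurement for $v_1$ and
$v_2$ whose inconclusive outcome is $Q_0$. The vector $x$ need not lie in $T$.

\begin{lemma}\label{L:filter}
In Theorem~\ref{T:two}, suppose that the second party also has a filter
$(Q_0,Q_1,Q_2)$ for $x$, of weight $\lambda$, which is adapted to the range of
$\tr_1\varphi\varphi^*$. Put $u=(1\ot x^*)\varphi$. Then in every model
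\[
\lambda^{-1}\la aE(Q_0)\Theta,\Theta\ra=(\pi(uu^*)\tau)(a)\qquad(a\in\cA_1).
\]
\end{lemma}

\begin{proof}
For $c=0,1,2$ let $\omega_c(a)=\la aE(Q_c)\Theta,\Theta\ra$ and
$Y_c=\tr_2((1\ot Q_c)\varphi\varphi^*)$. The $Y_c$ are positive operators on
$S$ with sum $\rho$, and $Y_0=\lambda uu^*$. The $\omega_c$ are positive
functionals with sum $\pi(\rho)\tau$. Thus the functionals
$\gamma_c=\omega_c-\pi(Y_c)\tau$ have sum zero.

Since $\cP$ spans the self-adjoint operators on $S$, we have
$\omega_c(\pi(b))=\tr bY_c$ for self-adjoint $b$. In particular
$\omega_c(\pi(q))=0$, where $q\in B(S)$ is the projection onto $\ker Y_c$. It
follows that
\begin{equation}\label{E:kill}
\gamma_c\pi(b)=\pi(b)^*\gamma_c=0\qquad\text{whenever }Y_cb=0 .
\end{equation}
For $c=1,2$ write $v_c=(z_c^*\ot1)\varphi$ with $z_c\in S$. Then
$\la Y_cz_c,z_c\ra=\la Q_cv_c,v_c\ra=0$ and $\la u,z_c\ra=\la v_c,x\ra\neq0$.
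The operator $b_c=z_cu^*/\la z_c,u\ra$ satisfies $Y_cb_c=0$ and
$Y_0(1-b_c)=0$. By \eqref{E:kill},
\[
\gamma_0=\pi(b_1)^*\gamma_0\pi(b_2)
=-\pi(b_1)^*(\gamma_1+\gamma_2)\pi(b_2)=0 .\qedhere
\]
\end{proof}

One filter can be adapted to two subspaces. The construction uses their
principal vectors with respect to a perturbed inner product.

\begin{lemma}\label{L:principal}
Let $T,T'$ be subspaces of $H$ of the same dimension $r\geq2$ which are not
orthogonal to each other. For almost every unit vector $x$ there is a filter
for $x$ adapted to both $T$ and $T'$.
\end{lemma}

\begin{proof}
For $0<\lambda<1$ put $G=1-\lambda xx^*$ and $[v,v']=\la Gv,v'\ra$. By the
singular value decomposition, $T$ and $T'$ have bases $(v_a)$ and $(v_a')$,
orthonormal for $[\cdot,\cdot]$, such that $[v_a,v_b']=0$ for $a\neq b$.

Suppose that each of the sets $\{a:\la v_a,x\ra\neq0\}$ and
$\{a:\la v_a',x\ra\neq0\}$ has at least two elements. A graph with at most two
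edges is bipartite, so the indices can be divided into classes $I_1,I_2$ which
both meet both sets. Let $R$ be the projection onto the span of
$G^{1/2}v_a,G^{1/2}v_a'$ for $a\in I_2$. Put $Q_1=G^{1/2}RG^{1/2}$ and
$Q_2=G-Q_1$. Then $Q_c$ annihilates $v_a$ and $v_a'$ for $a\in I_c$, and
$(\lambda xx^*,Q_1,Q_2)$ is the required filter.

It remains to arrange this situation. Let $P,P'$ be the projections onto
$T,T'$. We may assume $w=Px\neq0$. If $T=T'$, take $v_a'=v_a$ and choose the
basis so that none of its vectors is orthogonal to $x$.

Let $T\neq T'$. We claim that for almost every $x$,
\begin{equation}\label{E:generic}
\la(1-P')Px,x\ra\neq0,\qquad PP'x\notin\C Px .
\end{equation}
The first condition is generic because $(1-P')P\neq0$. For the second it is
enough to find one $x$ with $Px$ and $PP'x$ independent. If no $x\in T$ works,
then $PP'P=cP$, and our assumptions give $0<c<1$. Then $PP'(1-P)\neq0$. Choose
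$x_2\perp T$ with $PP'x_2\neq0$ and $x_1\in T$ independent of $PP'x_2$. The
vector $x_1+x_2$ works.

Assume \eqref{E:generic}, and suppose that all but one of the $v_a$, say
$v_2,\ldots,v_r$, are orthogonal to $x$. They span $T\ominus\C w$ and are fixed
by $G$. Hence $v_1$ and $v_1'$ are orthogonal to them in the original inner
product, so $v_1\in\C w$ and $Pv_1'\in\C w$. The $[\cdot,\cdot]$-orthogonal
projection of $w$ onto $T'$ is therefore a multiple of $v_1'$. Direct
substitution shows that this projection is
\[
P'w-\kappa P'x,\qquad\text{where}\quad
\kappa=\frac{\lambda\la(1-P')w,x\ra}{1-\lambda\|P'x\|^2}.
\]
Thus $PP'w-\kappa PP'x\in\C w$. By \eqref{E:generic}, this holds for at most
one $\kappa$, and so for at most one $\lambda$. The same argument with $T,T'$
interchanged excludes at most one more value. Any other $\lambda$ will do.
\end{proof}

We need two algebraic consequences of genuine entanglement. If $y$ is a tuple
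of vectors belonging to some of the parties, let $\hat y$ be their tensor
product and let $\psi_y=(1\ot\hat y^*)\psi$ be the resulting vector of the
remaining parties. The empty tuple is allowed. The first fact is a variant of
the projection lemma of \cite{PR,GG}.

\begin{lemma}\label{L:contract}
If $n\geq3$ and $\psi$ is genuinely entangled, then so is $\psi_x$ for almost
every $x\in H_j$.
\end{lemma}

\begin{proof}
Otherwise there is a division of the remaining parties for which the matrix
$\psi_x$ has rank at most one on a set of positive measure. Its $2\times2$
minors then vanish for all $x$. The elements of a linear space of matrices of
rank at most one have a common column factor or a common row factor. This
factor splits off from $\psi$, a contradiction.
\end{proof}

Call a linear functional $f$ on a tensor product \emph{irreducible} if
$f(z_1\ot\cdots\ot z_m)$ is an irreducible polynomial. Factors of a multilinear
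form are multilinear in complementary groups of variables. Hence the functional
given by a genuinely entangled vector is irreducible. For $m=1$ every nonzero
functional is irreducible.

\begin{lemma}\label{L:polar}
Let $f$ be an irreducible functional and $F$ a sesquilinear form on a tensor
product $Z_1\ot\cdots\ot Z_m$ of finite dimensional Hilbert spaces. Fix a rich
set of unit vectors in each of $Z_2,\ldots,Z_m$. Let $\Sigma$ consist of the
vectors $z\ot\hat y$, where $z\in Z_1$ is arbitrary and $y_2,\ldots,y_m$ belong
to these sets. Suppose that $F(v,v)=0$ for all $v\in\Sigma\cap\ker f$.
\begin{itemize}
\item[(i)] Then $F$ vanishes on $\ker f\times\ker f$.
\item[(ii)] If also $F(v,v)\geq0$ on $\Sigma$, then
$F(v,w)=cf(v)\overline{f(w)}$ for some $c\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
For arbitrary $z,z'$ and $y$ put
\[
p(z,z',y)=\bigl(f(z'\ot\hat y)z-f(z\ot\hat y)z'\bigr)\ot\hat y\in\ker f .
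\]
These vectors span $\ker f$. Indeed, if a functional $h$ annihilates them, then
\[
f(z'\ot\hat y)h(z\ot\hat y)=f(z\ot\hat y)h(z'\ot\hat y).
\]
The irreducible polynomial $f(z\ot\hat y)$ does not divide $f(z'\ot\hat y)$,
which is free of $z$. So it divides $h(z\ot\hat y)$, and $h$ is a multiple of
$f$.

With $p=p(z,z',y)$, the number $F(p,p)$ depends on each $y_k$ through a linear
function of $y_ky_k^*\ot y_ky_k^*$. It vanishes when all $y_k$ belong to the
rich sets. Freeing one variable at a time, we see that it vanishes identically.
A polynomial in $t$ and $\overline{t'}$ which vanishes for $t=t'$ is zero.
Hence $F(p(t),p(t'))=0$ for all parameters $t,t'$, which proves (i).

In case (ii), the Cauchy--Schwarz inequality on $Z_1\ot\hat y$ gives
$F(p(z,z',y),z''\ot\hat y)=0$ when the $y_k$ belong to the rich sets. Multiply
by the conjugate of an arbitrary multilinear form in $y$. The product again
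depends linearly on each $y_ky_k^*\ot y_ky_k^*$, so the equality holds for all
$y$. As above, it follows that $F(v,w)=0$ for $v\in\ker f$ and all $w$. The
same holds with the arguments interchanged. So $F$ has the stated form, and
$c\geq0$ because $\Sigma$ spans the space.
\end{proof}

We can now describe the experiment. From here on $\psi$ is as in the Main
Theorem. If $i\neq l$ and $y$ is a tuple indexed by the parties other than
$i,l$, then $\psi_y\in H_i\ot H_l$. Denote by $S_i(y)$ and $S_l(y)$ the ranges
of its two marginals. For each $j$ choose $(\dim H_j)^4$ orthonormal bases of
$H_j$, all independently according to Haar measure, and let $\cX_j$ be the set
of their vectors. Call two tuples \emph{neighbours} if they are equal, or if
they differ in exactly one place and their entries there come from different
bases. With probability one the following statements hold for all tuples with
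entries in the sets $\cX_j$.
\begin{itemize}
\item[(a)] Each $\cX_j$ is rich, and its vectors are pairwise nonproportional.
\item[(b)] All numbers $\la\psi,x_1\ot\cdots\ot x_n\ra$ are nonzero. For
$x\in\cX_j$ the functional $\la\,\cdot\,,\psi_x\ra$ is irreducible. All the
two-party vectors $\psi_y$ are entangled.
\item[(c)] If $y,y'$ are neighbours indexed by the parties other than $i,l$,
and $x\in\cX_l$, there is a filter for $x$ adapted to both $S_l(y)$ and
$S_l(y')$.
\end{itemize}
For (a), a random $P\ot P$ almost surely avoids any given proper subspace of
the span of all such operators, and that span has dimension at most
$(\dim H_j)^4$. Statement (b) follows from repeated use of
Lemma~\ref{L:contract} and Fubini's theorem. In (c), both subspaces almost
surely have the largest possible dimension, which is at least two. The trace of
the product of the two marginals on $H_l$ is a real polynomial in the
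independent entries of $y,y'$ which is not identically zero on $y=y'$. So the
subspaces are almost surely not orthogonal. They do not depend on the bases of
party $l$, and Lemma~\ref{L:principal} applies.

Fix bases satisfying (a)--(c). The experiment consists of
\begin{itemize}
\item the measurements $(P,1-P)$ for $P\in\cR_j$;
\item the measurements in the chosen bases;
\item for every ordered pair $(i,l)$ and every $y\in\prod_{m\neq i,l}\cX_m$,
the measurements of Theorem~\ref{T:two} for $\psi_y$, with $i$ as first party
and with a fixed rich set on $S_i(y)$;
\item one filter for each instance of (c).
\end{itemize}

Fix a model of this experiment. We study the first party, the others being
treated in the same way. Put $H'=H_2\ot\cdots\ot H_n$ and
$\cX'=\cX_2\times\cdots\times\cX_n$. For $x\in\cX'$ let $x^l$ be the tuple $x$
with $x_l$ removed, and note that $0\neq\psi_x\in H_1$. For each $l\geq2$
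choose from the experiment a filter for $x_l$ adapted to $S_l(x^l)$. Let
$\lambda_l$ be its weight and $F_l$ the representative of its outcome $Q_0$.
Define
\begin{equation}\label{E:omega}
\omega_x(a)=(\lambda_2\cdots\lambda_n)^{-1}\la aF_2\cdots F_n\Psi,\Psi\ra
\qquad(a\in\cA_1).
\end{equation}

\begin{lemma}\label{L:linear}
The functional $\omega_x$ does not depend on the choice of filters. There is a
linear map $\Omega$ from $B(H')$ to the normal functionals on $\cA_1$ with
$\Omega(\hat x\hat x^*)=\omega_x$ for $x\in\cX'$. It satisfies
\begin{equation}\label{E:stat}
\Omega(R)(E(Q))=\la(Q\ot R)\psi,\psi\ra
\end{equation}
for every outcome $Q$ of the first party. Moreover, $\Omega(vv^*)$ is positive
whenever $v=z\ot\hat y$ with $z\in H_2$ and $y\in\cX_3\times\cdots\times\cX_n$.
\end{lemma}

\begin{proof}
Fix $l\geq2$ and put $y=x^l$. The vector
$\Theta=\prod_{m\neq1,l}\lambda_m^{-1/2}F_m\Psi$, together with $\cA_1$ and
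$\cA_l$, is a two-party model for $\psi_y$. Theorem~\ref{T:two} and
Lemma~\ref{L:filter} give
\begin{equation}\label{E:line}
\omega_x=\pi(\psi_x\psi_x^*)\tau ,
\end{equation}
where the Wigner pair on $S_1(y)$ is constructed from $\Theta$ and does not
depend on the filter of party $l$. So that filter can be replaced by any other
admissible one. Changing the filters one at a time proves the first assertion.

Now let $x,x'\in\cX'$ be neighbours which differ in place $l$. By (c), for each
$m\neq1,l$ we can use a single filter for $x_m$ adapted to both $S_m(x^m)$ and
$S_m((x')^m)$. With this choice the vector $\Theta$ is the same for $x$ and
$x'$. Hence one Wigner pair satisfies \eqref{E:line} for both tuples. All pairs
obtained in this way, for fixed $l$ and $y$, extend the same map $E$ on the
chosen rich set in $S_1(y)$. By \eqref{E:recover}, at most one such pair
satisfies \eqref{E:line} for a given $x$. The graph on $\cX_l$ which joins
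vectors from different bases is connected. Therefore \eqref{E:line} holds with
a single pair for all $x_l\in\cX_l$.

Since $\psi_x\psi_x^*$ is a linear function of $x_lx_l^*$, the functionals
$\omega_x$ respect every real-linear relation among the projections $x_lx_l^*$
when the other entries are fixed. This holds for every $l$, and these
projections span the self-adjoint operators on $H_l$. Select a basis from each
of these spanning sets and expand one variable at a time. We obtain a real
multilinear extension of $x\mapsto\omega_x$, and its complexification defines
$\Omega$. Equation \eqref{E:stat} holds for $R=\hat x\hat x^*$ by
\eqref{E:omega}, and hence for all $R$. Finally, \eqref{E:line} with $l=2$
extends by linearity to arbitrary $x_2=z$, and its right side is positive.
\end{proof}

The next theorem produces a trace for the whole space $H_j$.

\begin{theorem}\label{T:many}
In every model of the experiment, each party $j$ has a Wigner pair
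$(\pi_j,\tau_j)$ on $H_j$ such that the support $s_j$ of $\tau_j$ is the
support of $a\mapsto\la a\Psi,\Psi\ra$ on $\cA_j$, and
\[
E(P)s_j=\pi_j(P)
\]
for every outcome $P$ of that party which is a projection.
\end{theorem}

\begin{proof}
Take $j=1$. For $R\in B(H')$ put $Y(R)=\tr_{H'}((1\ot R)\psi\psi^*)$. The map
$Y$ is onto $B(H_1)$ because the marginal of $\psi$ is invertible. For
$\xi\in\cX_1$ let $e_\xi$ represent $\xi\xi^*$ in its basis measurement, and
put $f_\xi(v)=\la\xi\ot v,\psi\ra$. By (b) this functional is irreducible, and
\[
\la Y(vw^*)\xi,\xi'\ra=f_\xi(v)\overline{f_{\xi'}(w)} .
\]

Suppose that $v=z\ot\hat y$ is as in Lemma~\ref{L:linear} and $f_\xi(v)=0$. By
\eqref{E:stat} the positive functional $\Omega(vv^*)$ vanishes at $e_\xi$. It
therefore vanishes on $e_\xi\cA_1$ and on $\cA_1e_\xi$. For positive
$a\in\cA_1$, apply Lemma~\ref{L:polar}(ii) to the form
$\Omega(vw^*)(e_\xi ae_\xi)$. We obtain a normal positive functional $\tau_\xi$
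such that
\begin{equation}\label{E:diag}
e_\xi\Omega(R)e_\xi=\la Y(R)\xi,\xi\ra\,\tau_\xi\qquad(R\in B(H')).
\end{equation}

Next let $\xi,\xi'$ be distinct vectors of one basis. The functionals $f=f_\xi$
and $g=f_{\xi'}$ are linearly independent. For $a\in\cA_1$,
Lemma~\ref{L:polar}(i) shows that $F(v,w)=\Omega(vw^*)(e_\xi ae_{\xi'})$
vanishes on $\ker f\times\ker f$ and on $\ker g\times\ker g$. Since
$\ker f+\ker g=H'$, it vanishes whenever one argument lies in
$\ker f\cap\ker g$. Passing to the two-dimensional quotient, we see that
$F(v,w)$ is a linear combination of $f(v)\overline{g(w)}$ and
$g(v)\overline{f(w)}$. Thus $\Omega(R)(e_\xi ae_{\xi'})$ is a fixed linear
combination of two off-diagonal entries of $Y(R)$. Together with
\eqref{E:diag}, this shows that for each chosen basis $\mathfrak b$,
\begin{equation}\label{E:basis}
\Omega(R)=\sum_{\xi\in\mathfrak b}\la Y(R)\xi,\xi\ra\,\tau_\xi
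\qquad\text{if $Y(R)$ is diagonal in $\mathfrak b$.}
\end{equation}

Choose $R_0$ with $Y(R_0)=1$ and put $\tau=\Omega(R_0)$. By \eqref{E:basis},
$\tau=\sum_{\xi\in\mathfrak b}\tau_\xi$ for every chosen basis. Hence $\tau$ is
positive and $e_\xi\tau=\tau e_\xi=\tau_\xi$ for all $\xi\in\cX_1$. Also
$\tau_\xi=\Omega(R)$ whenever $Y(R)=\xi\xi^*$. So \eqref{E:stat} gives
\[
\tau(E(Q))=\tr Q,\qquad \tau(e_\xi E(Q))=\la Q\xi,\xi\ra
\]
for all outcomes $Q$ of the first party. Lemma~\ref{L:wigner} now provides a
Wigner pair $(\pi,\tau)$ on $H_1$, with support $s$, such that
$\pi(\xi\xi^*)=e_\xi s$. By linearity, $\tau(\pi(a)E(Q))=\tr aQ$ for
self-adjoint $a$. If the outcome $P$ is a projection, then
$\tau((E(P)-\pi(P))^2)=0$, and so $E(P)s=\pi(P)$. In particular $q=1-s$
commutes with all these operators $E(P)$.

It remains to identify $s$. A projection in $\cA_1$ which annihilates $\Psi$ is
null for every $\omega_x$, and hence for $\tau$. So it suffices to prove
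$q\Psi=0$. Let $x\in\cX'$. For each $l\geq2$, let $F_l$ be either a filter
projection as in \eqref{E:omega}, or the representative of $x_lx_l^*$ in its
basis measurement. We claim that
\begin{equation}\label{E:support}
qF_2\cdots F_n\Psi=0 ,
\end{equation}
and use induction on the number of basis measurements involved. If there are
none, the claim follows from \eqref{E:diag}, since
$\omega_x(q)=\sum_{\xi\in\mathfrak b}\omega_x(e_\xi qe_\xi)=0$.

Suppose that party $l$ uses a basis measurement. A positive multiple $\Theta$
of $\prod_{m\neq1,l}F_m\Psi$ gives a two-party model for $\psi_{x^l}$. Let
$(\pi',\tau')$ be its Wigner pair. Replace $F_l$ by an admissible filter
projection. The induction hypothesis and Lemma~\ref{L:filter} show that the
positive functional $\pi'(\psi_x\psi_x^*)\tau'$ vanishes at $q$. The operators
$g_k$ in \eqref{E:recover} commute with $q$, so $\tau'(q)=0$. By
Theorem~\ref{T:two} we get $q\Theta=0$, which proves \eqref{E:support}.

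Finally, fix one basis for each party $l\geq2$ and sum \eqref{E:support} over
all their outcomes. This gives $q\Psi=0$.
\end{proof}

Each $\pi_j$ has a linear and a conjugate-linear part. To finish, we show that
the parties always use the same part, and then construct the isometries. The
latter are of the usual swap type \cite{MY,SB}. Robustness is obtained by
compactness, in the spirit of \cite{MPS}.

\begin{proof}[Proof of the Main Theorem]
Consider a model first. Put $p_j^\pm=(s_j\mp i\pi_j(i1))/2$ and
\[
\sigma_j^+(a)=\pi_j(a)p_j^+,\qquad \sigma_j^-(a)=\pi_j(\overline a)p_j^- .
\]
These are complex-linear $*$-homomorphisms with orthogonal ranges. For
self-adjoint $a$ we have $\pi_j(a)=\sigma_j^+(a)+\sigma_j^-(a^{\mathsf T})$.
For $\nu\in\{+,-\}^n$ define a positive operator $D_\nu$ on
$H_1\ot\cdots\ot H_n$ by
\[
\tr D_\nu(a_1\ot\cdots\ot a_n)
=\la\sigma_1^{\nu_1}(a_1)\cdots\sigma_n^{\nu_n}(a_n)\Psi,\Psi\ra .
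\]
Let $\Gamma_\nu$ be transposition on the factors with $\nu_j=-$. By
Theorem~\ref{T:many} and the prescribed probabilities of the basis
measurements,
\[
\sum_\nu\Gamma_\nu(D_\nu)=\psi\psi^* .
\]
The quadratic form of each summand is nonnegative on product vectors. It
therefore vanishes on the product vectors orthogonal to $\psi$. By
Lemma~\ref{L:polar}(ii), $D_\nu=c_\nu\Gamma_\nu(\psi\psi^*)$ with $c_\nu\geq0$.
If $\nu$ is not constant, then $\psi$ has two positive Schmidt coefficients
$t,t'$ across the corresponding division, and $\Gamma_\nu(\psi\psi^*)$ has the
eigenvalue $-tt'$. Hence $D_\nu=0$. For the two constant choices of $\nu$, the
operator $D_\nu$ is a multiple of $\psi\psi^*$ or of
$\overline\psi\,\overline\psi{}^{\,*}$, respectively.

Let $(h_{jk})_k$ be an orthonormal basis of $H_j$. Both $i1$ and the matrix
units of $B(H_j)$ are real polynomials in the projections $\xi\xi^*$,
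$\xi\in\cX_j$. So there are complex polynomials $g_{jk}^\pm$ in their
representatives, with coefficients independent of the model, such that
$g_{jk}^\pm s_j=\sigma_j^\pm(h_{j1}h_{jk}^*)$. They commute with $s_j$. Define
\[
T_jv=\sum_k\sum_\pm h_{jk}\ot\eta_\pm\ot g_{jk}^\pm v .
\]
The matrix unit relations give $T_j^*T_js_j=s_j$ and
$T_j\sigma_j^\pm(a)=(a\ot\eta_\pm\eta_\pm^*)T_js_j$. Consequently the component
of $T_1\cdots T_n\Psi$ along $\eta_{\nu_1}\ot\cdots\ot\eta_{\nu_n}$ has marginal
$D_\nu$ on $H_1\ot\cdots\ot H_n$. Let $\Pi$ be the projection onto the span of
$\psi\ot\eta_+^{\ot n}$ and $\overline\psi\ot\eta_-^{\ot n}$. We conclude that
the vectors
\begin{equation}\label{E:errors}
\begin{gathered}
(1-\Pi)T_1\cdots T_n\Psi,\qquad (T_jE(P)-\widetilde PT_j)\Psi,\\
(T_j^*T_j-1)\Psi,\qquad (T_j^*T_j-1)E(P)\Psi,\qquad (1-w_j)E(P)\Psi
\end{gathered}
\end{equation}
vanish in every model. Here $P\in\cR_j$, and $w_j\in\cA_j$ is any projection
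fixing $\Psi$, so that $w_j\geq s_j$.

Now take a $\delta$-realization. By Naimark's dilation theorem we may enlarge
each $K_j$ so that the finitely many measurements of party $j$ become
compressions of projective ones. We keep the notation $K_j$ and $E$ for the
dilated objects, and let $w_j$ project onto the original space. Define $T_j$ by
the same polynomials as before. The norms of these operators are bounded
independently of the realization.

The norms of the vectors \eqref{E:errors} tend to zero with $\delta$, uniformly
over all realizations. To see this, consider the universal $C^*$-algebra
generated by the projective measurements and the projections $w_j$, where
generators of different parties commute. Each realization defines a state on
it, and the squared norms in \eqref{E:errors} are the values of this state at
finitely many fixed elements. If the assertion failed along a sequence with
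$\delta\to0$, the GNS representation of a suitable weak$^*$ cluster point would
be a model in which one of these vectors is nonzero. This is impossible.

Put $L_j=K_j\oplus K_j$. Using the second summand on $\ker T_j$, extend the
partial isometry in the polar decomposition of $T_j$ to an isometry
$V_j:K_j\to H_j\ot\C^2\ot L_j$. Then $T_j=V_j|T_j|$, and
\[
\|(V_j-T_j)v\|=\|(1-|T_j|)v\|\leq\|(1-T_j^*T_j)v\|
\]
for every vector $v$. Thus $T_j$ can be replaced by $V_j$ in the first line of
\eqref{E:errors}, one party at a time, with errors tending uniformly to zero.
The last vector in \eqref{E:errors} allows us to replace $E(P)$ by its
compression to the original space. Restricting $V_j$ to that space gives
\eqref{E:state} and \eqref{E:meas}. If $\delta=0$, the dilated realization is
itself a model, and all the errors are zero.
\end{proof}

We now determine when the conjugate term is needed. Suppose that
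$(U_1\ot\cdots\ot U_n)\overline\psi=\psi$ for some unitaries $U_j$. Party $j$
can then apply $U_j$ on the summand labelled $\eta_-$, and the reference vector
in \eqref{E:state} becomes $\psi\ot\chi$. Conversely, suppose that some
experiment forces every $0$-realization to be carried to a vector $\psi\ot\chi$
by local isometries. Apply this to $\overline\psi$ with the conjugated
measurements. Comparing the ranks of the one-party marginals shows that all
marginals of $\chi$ have rank one. So $\chi$ is a product vector, and the
isometries give local unitaries carrying $\overline\psi$ to $\psi$.

An arbitrary pure state is a tensor product of one-party vectors and of
genuinely entangled vectors on disjoint groups of parties. The one-party
vectors can be appended by local isometries. For each of the other factors we
use the experiment of the Main Theorem, regarding the remaining parties as part
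of $K_0$. Thus every pure state is self-tested up to separate conjugations of
its genuinely entangled factors. No experiment can detect those conjugations.

The number of measurements in our experiment grows exponentially with $n$, and
the proof gives no explicit dependence of $\delta$ on $\varepsilon$. We do not
know how far the number of measurements can be reduced for general states.

\begin{thebibliography}{99}

\bibitem{AMP} Ac\'in, A., Massar, S., Pironio, S.: Randomness versus
nonlocality and entanglement. Phys. Rev. Lett. \textbf{108}, 100402 (2012)

\bibitem{BCAAS} Balanz\'o-Juand\'o, M., Coladangelo, A., Augusiak, R.,
Ac\'in, A., \v Supi\'c, I.: All pure multipartite entangled states of qubits
can be self-tested up to complex conjugation. arXiv:2412.13266

\bibitem{BP} Bamps, C., Pironio, S.: Sum-of-squares decompositions for a family
of Clauser--Horne--Shimony--Holt-like inequalities and their application to
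self-testing. Phys. Rev. A \textbf{91}, 052111 (2015)

\bibitem{CMV} Chen, R., Man\v cinska, L., Vol\v ci\v c, J.: All real projective
measurements can be self-tested. Nat. Phys. \textbf{20}, 1642--1647 (2024)

\bibitem{CGS} Coladangelo, A., Goh, K.T., Scarani, V.: All pure bipartite
entangled states can be self-tested. Nat. Commun. \textbf{8}, 15485 (2017)

\bibitem{GG} Gachechiladze, M., G\"uhne, O.: Completing the proof of ``Generic
quantum nonlocality''. Phys. Lett. A \textbf{381}, 1281--1285 (2017)

\bibitem{JR} Jacobson, N., Rickart, C.E.: Jordan homomorphisms of rings. Trans.
Amer. Math. Soc. \textbf{69}, 479--502 (1950)

\bibitem{Kad} Kadison, R.V.: Isometries of operator algebras. Ann. of Math.
\textbf{54}, 325--338 (1951)

\bibitem{MPS} Man\v cinska, L., Prakash, J., Schafhauser, C.: Constant-sized
robust self-tests for states and measurements of unbounded dimension. Commun.
Math. Phys. \textbf{405}, 221 (2024)

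\bibitem{MY} Mayers, D., Yao, A.: Self testing quantum apparatus. Quantum Inf.
Comput. \textbf{4}, 273--286 (2004)

\bibitem{McK} McKague, M.: Self-testing graph states. In: TQC 2011, Lecture
Notes in Comput. Sci. \textbf{6745}, 104--120. Springer (2014)

\bibitem{MM} McKague, M., Mosca, M.: Generalized self-testing and the security
of the 6-state protocol. In: TQC 2010, Lecture Notes in Comput. Sci.
\textbf{6519}, 113--130. Springer (2011)

\bibitem{MO} Miklin, N., Oszmaniec, M.: A universal scheme for robust
self-testing in the prepare-and-measure scenario. Quantum \textbf{5}, 424
(2021)

\bibitem{Mol} Moln\'ar, L.: Transformations on the set of all $n$-dimensional
subspaces of a Hilbert space preserving principal angles. Commun. Math. Phys.
\textbf{217}, 409--421 (2001)

\bibitem{NPVA} Navascu\'es, M., P\'al, K.F., V\'ertesi, T., Ara\'ujo, M.:
Self-testing in prepare-and-measure scenarios and a robust version of Wigner's
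theorem. Phys. Rev. Lett. \textbf{131}, 250802 (2023)

\bibitem{PSSTW} Paulsen, V.I., Severini, S., Stahlke, D., Todorov, I.G.,
Winter, A.: Estimating quantum chromatic numbers. J. Funct. Anal.
\textbf{270}, 2188--2222 (2016)

\bibitem{PR} Popescu, S., Rohrlich, D.: Generic quantum nonlocality. Phys.
Lett. A \textbf{166}, 293--297 (1992)

\bibitem{SB} \v Supi\'c, I., Bowles, J.: Self-testing of quantum systems: a
review. Quantum \textbf{4}, 337 (2020)

\bibitem{SBRAH} \v Supi\'c, I., Bowles, J., Renou, M.-O., Ac\'in, A.,
Hoban, M.J.: Quantum networks self-test all entangled states. Nat. Phys.
\textbf{19}, 670--675 (2023)

\bibitem{SCAA} \v Supi\'c, I., Coladangelo, A., Augusiak, R., Ac\'in, A.:
Self-testing multipartite entangled states through projections onto two
systems. New J. Phys. \textbf{20}, 083041 (2018)

\bibitem{YN} Yang, T.H., Navascu\'es, M.: Robust self-testing of unknown
quantum systems into any entangled two-qubit states. Phys. Rev. A \textbf{87},
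050102(R) (2013)

\end{thebibliography}
\end{document}
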